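\documentclass[fleqn]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\PP{\mathcal{P}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\R{\mathbf{R}}
\def\mj{\mathbf{1}}
\def\id{\mathrm{id}}
\def\Lip{\operatorname{Lip}}
\def\lk{\operatorname{lk}}
\def\Cone{\mathit{Cone}}
\def\Diff{\mathrm{Diff}}
\def\Part#1{\vspace{4ex}\noindent{\large\sc Part #1}}

\begin{document}

\title{Coherence of Stellar Exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{coherence, triangulation, stellar subdivision, Pachner move,
pentagon, Gale diagram, secondary polytope, mapping class group,
pseudo-isotopy}

\begin{abstract}
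By a theorem of Alexander and Newman, any two triangulations of a
piecewise linear manifold are connected by stellar exchanges. These moves
include stellar subdivisions, welds and Pachner moves, and the simplest of
them is associativity. This paper determines the relations among them. We
postulate that exchanges are natural and invertible, that disjoint
exchanges commute, and that a polygon commutes for every planar Gale
diagram. In each dimension this makes finitely many schemata, among which
are Mac Lane's pentagon and the Yang--Baxter hexagon. We prove that for
closed manifolds of any dimension other than $4$ and $5$ these equations
are complete: two sequences of exchanges are equal by the equations if and
only if the homeomorphisms they induce are isotopic. So the equations
present the piecewise linear mapping class groups. In every dimension $n$
the possible failure of coherence is a quotient of the group of components
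of the smooth pseudo-isotopy space of the $(n-1)$-sphere, and the proof
ends with Cerf's theorem. For singular polyhedra, where the theorem of
Alexander and Newman still holds, coherence fails.
\end{abstract}

\maketitle

\begin{tabbing}
{\bf Contents}\\[1ex]
1. \hspace{.8em} \= {\it Introduction}\\[1ex]
{\small\sc Part I}\\
2. \> {\it Exchanges}\\
3. \> {\it The category $\E$}\\
4. \> {\it Four polygons}\\
5. \> {\it $\E$ and $\M$}\\
6. \> {\it Regular subdivisions}\\
7. \> {\it $\PP$ and $\E$}\\[1ex]
{\small\sc Part II}\\
8. \> {\it The group $\A_n$}\\
9. \> {\it Births and deaths}\\
10. \> {\it The group $\Cone_n$}\\
11. \> {\it Smoothing the last coordinate}\\
12. \> {\it $\A_n$ and pseudo-isotopies}\\[1ex]
{\small\sc Part III}\\
13. \> {\it $\A_n$ and $\E$}\\
14. \> {\it Coherence of $\E_n$}\\
15. \> {\it Incoherence of $\E$}\\[1ex]
{\it References}
\end{tabbing}

\section{Introduction}

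A bracketing of a product may be drawn as a triangulation of a polygon, and
an application of associativity then replaces one diagonal of a
quadrilateral by the other. Mac Lane's coherence theorem \cite{ML63} says
that every relation among these replacements follows from some squares and
one pentagon. Do\v sen and Petri\'c \cite{DP15} proved a theorem of the
same kind for operads, where there are two associativities and the pentagon
is joined by further polygons, the Yang--Baxter hexagon among them. They
stress the difference between building coherence into a definition and
deriving it from a short list of equations. In this paper we look for such
a list when the polygon is replaced by a manifold of arbitrary dimension.

The generators have been known for a century. A \emph{stellar exchange}
replaces a part $A*\partial B*L$ of a simplicial complex by
$\partial A*B*L$, where $A$ and $B$ are simplices and $L$ is a complex.
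Stellar subdivisions, their inverses, and Pachner moves are special cases.
Newman \cite{N26} and Alexander \cite{A30} showed that piecewise linearly
(PL) homeomorphic complexes are connected by such moves, and Pachner
\cite{P91} showed that for closed manifolds his moves suffice (see
\cite{L99} for both results). This is what one needs to show that a number
computed from a triangulation is an invariant of a manifold. If what is
computed is an object of a category, and every move gives an isomorphism,
then one needs the relations among the moves too.

We define a category $\E$ whose objects are complexes and whose arrows are
generated by exchanges and simplicial isomorphisms. Apart from
bookkeeping, its equations say that disjoint exchanges commute, and that a
certain polygon commutes for each finite family of vectors in the plane
with sum zero. In dimension $n$ these families have at most $n+3$ members.
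So there are finitely many equational schemata, in which links play the
role that variables for objects play in Mac Lane's pentagon.

Not all diagrams can commute in $\E$, because a sequence of exchanges
induces a PL homeomorphism, which need not be isotopic to the identity.
Coherence means here that this is the only obstacle. The isotopy class
plays the role that the underlying permutation plays in coherence for
symmetric monoidal categories. Our main result (Theorems \ref{defect} and
\ref{main}) is the following.

\medskip
\noindent{\sc Coherence.} \emph{Let $n\neq 4,5$. Two sequences of exchanges
and isomorphisms between the same two closed combinatorial $n$-manifolds
are equal in $\E$ if and only if they induce PL isotopic homeomorphisms.
For every $n$, the automorphism group in $\E$ of a closed connected
combinatorial $n$-manifold is an extension of its PL mapping class group by
an abelian quotient of $\pi_0\,\C(S^{n-1})$, where $\C(S^{n-1})$ is the
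group of smooth pseudo-isotopies of the sphere.}
\medskip

\noindent The statement for $n\neq 4,5$ is combinatorial, but its proof is
not, and there is a reason for that. The theorem of Alexander and Newman
holds for all polyhedra. We show in Theorem \ref{fail} that coherence does
not, and that it is pseudo-isotopies that obstruct it.

As far as we know, complete sets of local relations were known previously
only for surfaces. For ideal triangulations of surfaces, squares and
pentagons present the Ptolemy groupoid (see \cite{Pe12}), and Gaifullin
\cite{G04} found generators for the cycles of Pachner moves on the
2-sphere. In higher dimensions, polygons of moves and secondary polytopes
have been used as a source of relations and of invariants (see
\cite{K22}, \cite{FMN19} and \cite{BLM24}). Our polygons are the
two-dimensional faces of the secondary polytopes of \cite{GKZ94}, and what
is new is that nothing else is needed. Mn\"ev \cite{Mn07} showed that a
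category of ball complexes classifies PL bundles. His theorem holds in all
dimensions and gives the whole homotopy type, but the arrows of his
category are arbitrary subdivisions, and it is not given by a finite list
of schemata.

The paper has three parts. In the first (Sections 2--7) we introduce $\E$,
and construct a functor $\Phi$ that turns every PL homeomorphism into an
arrow of $\E$. The idea of factorizing a subdivision by varying heights is
that of Morelli \cite{Mo96} and W\l odarczyk \cite{W97}. Independence of
the choices comes from simple connectivity, as in the topological proofs of
coherence in \cite{CL24}. After this part it remains to show that $\Phi$
kills the homeomorphisms isotopic to the identity. The usual tool for that,
Alexander's trick of shrinking a homeomorphism to a point, has no
counterpart among our equations.

In the second part (Sections 8--12) we measure what is lost without that
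trick. We divide the group of compactly supported PL homeomorphisms of
$\R^n$ by those that slide points along parallel lines, and show that the
quotient $\A_n$ is generated by smooth pseudo-isotopies. Elementary
homeomorphisms of this sort go back to the linear moves of Hudson and
Zeeman \cite{HZ64} and the glides of Epstein \cite{E70}, and the
approximations we use are Whitehead's (see \cite{Mu66}). Cerf's theorem
\cite{C70} then makes $\A_n$ vanish for $n\geq 6$.

In the third part (Sections 13--15) we show that $\Phi$ kills the slides,
by encoding triangulations of a box as words and sorting the words. This
yields coherence. The last section has the counterexample.

We do not decide whether coherence holds in dimensions 4 and 5. We show
that it does if every compactly supported diffeomorphism of $\R^4$ is
isotopic to the identity through such diffeomorphisms. Our theorem applies
to sequences of Pachner moves, but the derivation of an equation between
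two such sequences may pass through other exchanges, and we do not claim
that these can be avoided. Manifolds with boundary are not treated.

\Part{I}

\section{Exchanges}

A \emph{complex} is a finite abstract simplicial complex, with the empty
set as a simplex. Its polyhedron $|K|$ consists of the nonnegative real
functions on the vertices that have sum 1 and whose support is a simplex.
We write $*$ for the join. A finite set $A$ stands also for the complex of
its subsets, and $\partial A$ is the complex of its proper subsets. For
basic PL topology we refer to \cite{RS72}.

Let $A$ and $B$ be disjoint nonempty sets with at least three elements
altogether. Suppose that
\[
A\in K,\qquad B\notin K,\qquad \lk(A,K)=\partial B*L
\]
for a complex $L$ with no vertex in $A\cup B$. Let $K'$ be obtained from
$K$ by replacing $A*\partial B*L$ by $\partial A*B*L$. Then we have the
\emph{exchange}
\[
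\kappa(A,B)\colon K\to K',
\]
and also the exchange $\kappa(B,A)\colon K'\to K$. An exchange is a
\emph{stellar subdivision} when $B$ is a singleton, a \emph{weld} when $A$
is a singleton, and a \emph{Pachner move} when $L=\{\emptyset\}$.

A real function $z$ on vertices has \emph{type} $(A,B)$ when it is positive
on $A$, negative on $B$, zero elsewhere, and has sum zero. For such a $z$
let
\[
h_z(x)=x-\Big(\min_{a\in A}\frac{x_a}{z_a}\Big)\,z.
\]
This is a PL homeomorphism from $|K|$ to $|K'|$, with inverse $h_{-z}$. It
fixes the points whose support does not contain $A$.

\begin{rem}\label{geom}
Suppose $A*\partial B*L$ and $\partial A*B*L$ are two linear triangulations
of the same set in an affine space, and $z$ is an affine dependence of the
points of $A\cup B$. Then $h_z$ is the identity map of that set.
\end{rem}

\begin{rem}\label{isot}
The PL isotopy class of $h_z$ does not depend on $z$.
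\end{rem}

\noindent To justify the last remark, note that $|A*\partial B*L|$ is PL
homeomorphic to the cone on $|\partial A*\partial B*L|$. The map
$h_{z'}^{-1}h_z$ is supported in this cone and fixes its base, so
Alexander's trick applies.

\section{The category $\E$}

A \emph{Gale diagram} is a finite set $Z$ with a family $(g_v)_{v\in Z}$ of
nonzero vectors that span $\R^2$ and have sum zero. A vector $\omega$ is
\emph{generic} when it lies on none of the lines $\R g_v$. For a generic
$\omega$ we have the complex
\[
T_\omega=\{S\subseteq Z\mid \omega \text{ is a nonnegative combination of
the } g_v \text{ with } v\notin S\}.
\]
Let $r_1,\ldots,r_m$ be the distinct rays spanned by the vectors $g_v$, in
counterclockwise order starting from $\omega$. Let $A_i$ be the set of
those $v$ for which $g_v$ is strictly to the left of the directed line
through $r_i$, and let $B_i$ be the set of those for which it is strictly
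to the right.

The objects of $\E$ are the complexes. The \emph{basic arrow terms} are the
simplicial isomorphisms $\theta\colon K\to K'$, which include the
identities $\mj_K$, and the exchanges. Arrow terms are closed under
composition. The equations of $\E$ are generated by the categorial
equations, the equations that say how isomorphisms compose, and the
following \emph{axiomatic equations}. An equation is postulated whenever
both of its sides are arrow terms with the same source $K$ and the same
target, and its proviso holds.
\begin{align*}
&(\kappa\ \mathit{nat}) &&
\theta'\circ\kappa(A,B)=\kappa(\vartheta A,\vartheta B)\circ\theta,
\end{align*}
provided $\theta$ and $\theta'$ are restrictions of one injective map
$\vartheta$ on vertices;
\begin{align*}
&(\kappa\kappa) && \kappa(B,A)\circ\kappa(A,B)=\mj_K;\\[1ex]
&(\kappa\ \mathit{com}) &&
\kappa(A',B')\circ\kappa(A,B)=\kappa(A,B)\circ\kappa(A',B'),
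\end{align*}
provided $A\cup A'\notin K$;
\begin{align*}
&(\kappa\ \mathit{pol}) &&
\kappa(A_m,B_m)\circ\ldots\circ\kappa(A_1,B_1)=\mj_K,
\end{align*}
provided the $A_i$ and $B_i$ come from a Gale diagram on $Z$ and a generic
$\omega$, and the simplices of $K$ included in $Z$ are exactly those of
$T_\omega$.

This defines the category $\E$, which is a groupoid. We write $\E_n$ for
its full subcategory on the closed combinatorial $n$-manifolds, where
$n\geq 1$. It is a union of components of $\E$.

The maximal simplices of $T_\omega$ have $|Z|-2$ vertices, so in $\E_n$ we
have $|Z|\leq n+3$. The complex $T_\omega$ and the sets $A_i$ and $B_i$
depend only on the cyclic arrangement of the vectors $\pm g_v$ and
$\omega$. Hence $(\kappa\ \mathit{pol})$ amounts in $\E_n$ to finitely many
schemata.

\section{Four polygons}

Only the first example of this section is used later. The others show how
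familiar coherence conditions occur in $(\kappa\ \mathit{pol})$.

\begin{exa}\label{tri}
Let $A$ and $B$ have at least two elements each, and let $c$ be a new
vertex. Give the elements of $A$, of $B$ and of $\{c\}$ vectors at the
angles $0^\circ$, $120^\circ$ and $240^\circ$, and put $\omega$ at
$180^\circ$. Then $T_\omega=A*\partial B$, and the successive exchanges are
$\kappa(A,B)$, $\kappa(B,\{c\})$ and $\kappa(\{c\},A)$. With
$(\kappa\kappa)$ we obtain, whenever $\kappa(A,B)$ is defined,
\[
(\kappa\ \mathit{tri})\qquad
\kappa(A,B)=\kappa(\{c\},B)\circ\kappa(A,\{c\}).
\]
\end{exa}

\begin{exa}
If the vectors lie on two lines, then $T_\omega$ is a join
$(A*\partial B)*(A'*\partial B')$, and the polygon is a square. It says
that an exchange commutes with an exchange made in its link.
\end{exa}

\begin{exa}
Five unit vectors equally spaced on the circle give the five triangulations
of a convex pentagon. The equation is Mac Lane's pentagon.
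\end{exa}

\begin{exa}
Six unit vectors equally spaced on the circle give the six triangulations
of a triangular prism, which correspond to the orderings of its three
vertical edges. Each exchange transposes two neighbours in the ordering,
and the equation is the Yang--Baxter hexagon, as in the equation
$(\theta\ \mathrm{YB})$ of \cite{DP15}.
\end{exa}

\section{$\E$ and $\M$}

Let $\PP$ be the category whose objects are the complexes and whose arrows
from $K$ to $K'$ are the PL homeomorphisms $|K|\to|K'|$. Let $\M$ be the
quotient of $\PP$ by PL isotopy. A \emph{realization} of an arrow term of
$\E$ is the arrow of $\PP$ obtained by replacing each exchange in it by
some $h_z$ of the corresponding type.

\begin{lem}\label{sound}
The two sides of every axiomatic equation have a common realization.
\end{lem}

\begin{proof}
This is clear for $(\kappa\ \mathit{nat})$ and $(\kappa\kappa)$. In
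$(\kappa\ \mathit{com})$ the simplex $A'$ does not contain $B$, and
$A\cup A'\notin K$. So $A'$ belongs neither to $A*\partial B*L$ nor to
$\partial A*B*L$. The same holds with the two exchanges interchanged. Hence
each homeomorphism fixes the points moved by the other and their images,
and the two commute.

For $(\kappa\ \mathit{pol})$, let $U$ be the space of the functions
$v\mapsto\xi(g_v)$ on $Z$, where $\xi$ is a linear form. For every $i$, a
form that vanishes on $r_i$ gives an element of $U$ of type $(A_i,B_i)$.
With these choices the realization $h$ of the left-hand side satisfies
$h(x)-x\in U$ for all $x\in|K|$. Suppose $h(x)-x$ is given by $\xi\neq 0$.
The set $S$ on which $h(x)-x$ is positive is a simplex of $K$ included in
$Z$, so $S\in T_\omega$. Being generic, $\omega$ is a positive combination
of two independent vectors $g_v$ with $v\notin S$, and so $\xi(\omega)<0$.
The set on which $h(x)-x$ is negative gives $\xi(\omega)>0$ in the same
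way. This contradiction shows that $h$ is the identity.
\end{proof}

With Remark \ref{isot} we obtain a functor $\pi\colon\E\to\M$, which maps
an arrow to the isotopy class of its realizations. Coherence is the
faithfulness of $\pi$.

\section{Regular subdivisions}

Let $V\subseteq|K|$ be a finite set that contains the vertices of $K$, and
let $\eta\in\R^V$. A \emph{cell} of $\eta$ is the subset of
$V\cap|\sigma|$ on which $\eta-\ell$ attains its minimum over
$V\cap|\sigma|$, for some $\sigma\in K$ and some affine function $\ell$.
Let $U_\eta\subseteq\R^V$ be spanned by the affine dependences of the
cells. We use the following standard facts, applied to each simplex of $K$
(see \cite{GKZ94}, Chapter 7, and \cite{DRS10}, Chapters 2 and 5).

\begin{itemize}
\item[(R1)] The convex hulls of the cells make a polytopal subdivision of
$K$. The points of a cell that lie on a face of its convex hull make a
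cell.
\item[(R2)] For small $\eta'$, the cells of $\eta+\eta'$ are obtained by
subdividing each cell of $\eta$ according to $\eta'$.
\item[(R3)] The sets of those $\eta$ that have the same cells are the
relatively open cones of a complete polyhedral fan in $\R^V$. The cone of
$\eta$ is open in the annihilator of $U_\eta$.
\end{itemize}

In a \emph{chamber}, where $U_\eta=0$, the cells make a simplicial
subdivision of $K$. Such subdivisions are called \emph{regular}. We name
their vertices by points of $|K|$; by $(\kappa\ \mathit{nat})$ the names do
not matter. The complex $K$ is a regular subdivision of itself.

On a \emph{wall}, $U_\eta$ is spanned by one vector $z$, of some type
$(A,B)$. The cells that contain $A\cup B$ are iterated pyramids over the
minimal dependent set $A\cup B$, and the other cells are affinely
independent. The set $A\cup B$ has exactly the two triangulations
$A*\partial B$ and $\partial A*B$. So by (R2) the subdivisions on the two
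sides of the wall differ by $\kappa(A,B)$. Hence a path in general position
between two chambers determines an arrow term of $\E$. By Remark
\ref{geom}, the identity map of $|K|$ is a realization of this term.

\begin{lem}\label{path}
Two paths in general position with the same endpoints determine the same
arrow of $\E$.
\end{lem}

\begin{proof}
Put a homotopy between the paths in general position. By $(\kappa\kappa)$
it is enough to show that a small loop around a cone of codimension two
determines an identity. Let $\eta$ be in that cone and let $U=U_\eta$. By
(R2) the subdivision given by $\eta+\eta'$ depends only on the linear form
$\omega\in U^*$ defined by $\eta'$. Along the loop, $\omega$ goes once
around the origin. There are two cases.

Suppose some cell has all of $U$ as its space of dependences. Let $Z$ be
the union of the supports of the elements of $U$. Every such cell is an
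iterated pyramid over $Z$, so $Z$ is a cell. The evaluations
$g_v\in U^*$, for $v\in Z$, make a Gale diagram. A set $S\subseteq Z$ is a
simplex of the triangulation of $Z$ given by $\eta'$ when $\eta'$ differs
by an affine function from a nonnegative function that vanishes on $S$.
This means exactly that $S\in T_\omega$. Any other dependent cell is an
iterated pyramid over a minimal dependent set, which is a cell included in
$Z$, and hence a face of $Z$. So $T_\omega$ determines the whole
subdivision, and the walls crossed by the loop correspond to the rays
$r_i$. The dependence annihilated by $r_i$ has, up to sign, the type
$(A_i,B_i)$, and $A_i\in T_\omega$ just before $\omega$ reaches $r_i$. So
the exchange at $r_i$ is $\kappa(A_i,B_i)$. Finally, a simplex of the
subdivision with vertices in $Z$ lies in the convex hull of $Z$, and so it
belongs to $T_\omega$. The loop is therefore an instance of
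$(\kappa\ \mathit{pol})$.

Otherwise the dependent cells are iterated pyramids over minimal dependent
sets $Z_1,\ldots,Z_m$, no two of which lie in one cell. Each $Z_i$ may be
triangulated in either of its two ways, independently of the others, and
all the $2^m$ choices give subdivisions of $K$. A cell that contains the
positive or the negative part of $Z_i$ contains all of $Z_i$. So the
exchanges at different $Z_i$ commute by $(\kappa\ \mathit{com})$. The loop
makes each of them once in each direction, and $(\kappa\kappa)$ finishes
the proof.
\end{proof}

So for a regular subdivision $T$ of $K$ we have an arrow
$\rho(K,T)\colon K\to T$. It does not depend on $V$, since we may add
points to $V$ and give them very large heights along the whole path.

\begin{lem}\label{trans}
If $T$ is a regular subdivision of $K$ and $T'$ is a regular subdivision of
$T$, then $T'$ is a regular subdivision of $K$, and
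$\rho(K,T')=\rho(T,T')\circ\rho(K,T)$.
\end{lem}

\begin{proof}
Let $V$ be the set of vertices of $T'$. Take heights that give $T$, and
extend them affinely over the simplices of $T$ to $\eta\in\R^V$. Let
$\eta'_s$ be a path that defines $\rho(T,T')$. By (R2), for small
$\varepsilon>0$ the path $\eta+\varepsilon\eta'_s$ in the fan for $K$
passes through the same sequence of subdivisions. Now apply Lemma
\ref{path}.
\end{proof}

\begin{lem}\label{common}
Finitely many PL triangulations $K_1,\ldots,K_m$ of a polyhedron have a
common subdivision that is a regular subdivision of each of them.
\end{lem}

\begin{proof}
Let $K_0$ be any common subdivision. Take finitely many affine functions on
the space spanned by $|K_i|$ such that every simplex of $K_0$ is a union of
cells of the arrangement of their zero sets, and let $f_i$ be the sum of
their absolute values. Then $f_i$ is convex on the simplices of $K_i$, and
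its domains of linearity refine $K_0$. Let $Q$ be the common refinement of
these $m$ polytopal subdivisions. Every $f_j$ is convex on the simplices of
$K_0$. So for small $\varepsilon>0$ the function
$f_i+\varepsilon\sum_jf_j$ is convex on the simplices of $K_i$, with the
polytopes of $Q$ as its domains of linearity. Add to it one and the same
small generic function on the vertices of $Q$. By (R2) we obtain the same
triangulation for every $i$.
\end{proof}

\section{$\PP$ and $\E$}

Let $h\colon|K|\to|K'|$ be a PL homeomorphism. By Lemma \ref{common} there
are regular subdivisions $T$ of $K$ and $T'$ of $K'$ such that $h$ is a
simplicial isomorphism $\theta\colon T\to T'$. Let
\[
\Phi(h)=\rho(K',T')^{-1}\circ\theta\circ\rho(K,T).
\]
By Lemma \ref{trans} and $(\kappa\ \mathit{nat})$ this arrow does not
change when $T$ and $T'$ are replaced by corresponding regular subdivisions
of them. By Lemma \ref{common} it is then independent of all choices. The
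same lemma, applied to three triangulations, shows that $\Phi$ preserves
composition.

\begin{prop}\label{Phi}
The functor $\Phi\colon\PP\to\E$ maps every realization of an arrow term
$u$ to $u$. Every $h$ is a realization of an arrow term for $\Phi(h)$.
\end{prop}

\begin{proof}
The second assertion holds because the identity realizes the arrows
$\rho$. For the first, it is clear that $\Phi(\theta)=\theta$, and we must
show that $\Phi(h_z)=\kappa(A,B)$.

If $B=\{b\}$, then $h_z$ is a simplicial isomorphism onto $K'$ from the
stellar subdivision $T$ of $K$ at a point $p$ in the interior of $A$.
Lowering the height of $p$ we pass from $K$ to $T$ across a single wall. So
$\rho(K,T)=\kappa(A,\{p\})$, and we apply $(\kappa\ \mathit{nat})$. Welds
are dealt with by taking inverses. In the remaining case take a new vertex
$c$ and write $z=z'+z''$, with $z'$ of type $(A,\{c\})$ and $z''$ of type
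$(\{c\},B)$. Then $h_z=h_{z''}h_{z'}$, and we apply
$(\kappa\ \mathit{tri})$.
\end{proof}

So $\Phi$ is full, and $\pi\Phi(h)$ is the isotopy class of $h$. Hence
$\pi$ is full, which gives the theorem of Alexander and Newman again. We
also have the following.

\begin{cor}\label{kernel}
The kernel of $\pi$ on the automorphism group of $K$ in $\E$ consists of
the arrows $\Phi(h)$ with $h$ PL isotopic to the identity.
\end{cor}

\Part{II}

\section{The group $\A_n$}

This part does not depend on the preceding one. Let $G_n$ be the group of
PL homeomorphisms of $\R^n$ with compact support. A \emph{slide} is an
element of $G_n$ that maps every line parallel to some fixed vector to
itself. Let $N_n$ be the normal subgroup generated by the slides, and let
$\A_n=G_n/N_n$. We write $[h]$ for the class of $h$, and $\Lip$ for the
Lipschitz constant. Note that $\A_1$ is trivial.

\begin{lem}\label{basic}
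\begin{itemize}
\item[(i)] The group $\A_n$ is abelian.
\item[(ii)] The class $[h]$ does not change when $h$ is conjugated by an
orientation-preserving PL homeomorphism of $\R^n$.
\item[(iii)] Let $h\in G_n$, and let $h'$ be a PL map that is the identity
outside a compact set. If $\Lip(h'-h)\cdot\Lip(h^{-1})<1$, then $h'\in G_n$
and $[h']=[h]$.
\end{itemize}
\end{lem}

\begin{proof}
For (i) we use the commutator argument of \cite{E70}. Take a slide $s$ and
an open ball $O$ disjoint from $s(O)$. If $g$ and $h$ are supported in $O$,
then their commutator equals the commutator of $gsg^{-1}s^{-1}\in N_n$ and
$h$. Any two elements of $G_n$ can be conjugated simultaneously into $O$.

By the PL disc theorem, the homeomorphism in (ii) agrees on the support of
$h$ with an element of $G_n$.

In (iii) we have $h'h^{-1}=\id+\delta$ with $\Lip(\delta)<1$. Let $g_i$ be
$\id+(\delta_1,\ldots,\delta_i,0,\ldots,0)$. By the contraction principle
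$g_i$ is a homeomorphism, and $g_ig_{i-1}^{-1}$ is a slide along the $i$-th
axis.
\end{proof}

We write $\A_n$ additively. From now on in this part $n\geq2$, and the
points of $\R^n$ are written $(x,t)$ with $x\in\R^{n-1}$.

\section{Births and deaths}

A map of the form $(x,t)\mapsto(h_t(x),t)$ is \emph{level-preserving}. A
\emph{path} is a level-preserving PL homeomorphism of $\R^n$ such that the
$h_t$ have their supports in one compact set, $h_t=\id$ for all
sufficiently low $t$, and $h_t$ is independent of $t$ for all sufficiently
high $t$. Paths make a group under composition.

For a homeomorphism $k$ of $\R^{n-1}$ with compact support let
\[
k^{a}(x)=a\,k(x/a)\ \text{ for } a>0,\qquad k^0=\id.
\]
If $k$ is PL, then $k^a(x)$ is PL in $(x,a)$. We have $(kl)^a=k^al^a$.

Suppose a path $h$ has reached its final value $k$. We \emph{close} it by
replacing $k$, from some later time on, by $k^{a(t)}$, where the PL
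function $a$ decreases strictly from 1 to 0 and then stays 0. The result is
in $G_n$, and we write $\chi(h)\in\A_n$ for its class. Different choices of
$a$ give results conjugate by a reparametrization of $t$, so $\chi(h)$ is
well defined. For the same reason it is invariant under increasing PL
reparametrizations of $t$. Using one $a$ for two paths, we see that $\chi$
is a homomorphism. If $h\in G_n$, then $\chi(h)=[h]$.

Conjugating all the $h_t$ by $\gamma\in G_{n-1}$ does not change $\chi(h)$.
Indeed, this amounts to conjugating $h$ by a path that reaches $\gamma$
before $h$ starts, and $\A_n$ is abelian.

For a PL isotopy $u=(u_t)$ with compact support, defined on an interval
$[s,s']$, let $\chi(u)$ be $\chi$ of the path that equals $u_s^{-1}u_t$ on
this interval and is constant before and after it. By what we have just
seen,
\[
\chi(uv)=\chi(u)+\chi(v).
\]
Moreover, $\chi$ is additive when the interval is split in two, and it
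vanishes on constant isotopies. Call $u$ \emph{small} when
$\Lip(u_t-\id)\leq 1/4$ for all $t$.

\begin{rem}\label{small}
If $u$ is small, then $\chi(u)=0$.
\end{rem}

\noindent Indeed, $\Lip(u_s^{-1}u_t-\id)<1$. As in Lemma \ref{basic}(iii),
the path is a product of paths each of which changes only one coordinate of
$x$. When we close such a path we obtain a slide.

A \emph{birth} of $k\in G_{n-1}$ is an isotopy $k^{a(t)}$ in which $a$
increases strictly from 0 to 1. In a \emph{death} it decreases strictly
from 1 to 0. The value of $\chi$ on a birth of $k$ is a homomorphism in
$k$. It vanishes when $k$ is a slide, since the closed path is then a
slide. So it defines a homomorphism
\[
\Sigma\colon\A_{n-1}\to\A_n.
\]

\begin{rem}\label{death}
If $u$ is a death, then $\chi(u)=0$.
\end{rem}

\noindent To justify this, note that a birth of $k$, followed by a pause
and by a death of $k$, is the birth closed. So it has the same value of
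$\chi$ as the birth alone.

\begin{lem}\label{local}
Let $h\in G_n$ be level-preserving, and affine on the simplices of a
triangulation $K$ of $\R^n$ whose vertices have distinct last coordinates.
For every $t_0$ and all sufficiently small $\delta>0$, the value of $\chi$
on the restriction of $h$ to $[t_0,t_0+\delta]$ is in $\Sigma\A_{n-1}$, and
its value on the restriction to $[t_0-\delta,t_0]$ is $0$.
\end{lem}

\begin{proof}
We may assume $t_0=0$. Triangulate the polytopal complex that $K$ cuts out
on the level $t=0$, and let $\lambda_w$ be the barycentric coordinate of a
vertex $w$ of this triangulation. At most one vertex $v$ of $K$ is on this
level. If there is none, read $\lambda_v$ as 0. Let $\Omega$ be a compact
neighbourhood, in the level, of the part of the support of $h$ that lies
there. Let $w_1,\ldots,w_m$ be the vertices other than $v$ of the simplices
that meet $\Omega$, and write $\lambda_i$ for $\lambda_{w_i}$.

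The function $t$ is not constant on the simplex of $K$ that has $(w_i,0)$
in its interior. So there is a vector $(X_i,1)$ parallel to this simplex.
Let $(X'_i,1)$ be its image under the affine map that $h$ induces on the
simplex. For a small $\varepsilon>0$ and $t\geq0$, define PL functions
$\mu_i(x,t)$ by
\[
\mu_1+\ldots+\mu_i=\min\big(t,\ \varepsilon(\lambda_1+\ldots+\lambda_i)\big).
\]
Then $0\leq\mu_i\leq\varepsilon\lambda_i$, and the Lipschitz constant of
$\mu_i$ in $x$ is $O(\varepsilon)$. Put
\[
q_t(x)=x+\sum_i\mu_i(x,t)X_i,\qquad
p_t(h_0(x))=h_0(x)+\sum_i\mu_i(x,t)X'_i.
\]
For small $\varepsilon$ these are small isotopies with $p_0=q_0=\id$. We
claim that for small $t$
\[
(*)\qquad h_tq_t(x)=p_th_0(x)\quad\text{unless }
x\in\Omega\text{ and }\varepsilon(1-\lambda_v(x))<t.
\]

If $x\in\Omega$ and $\varepsilon(1-\lambda_v(x))\geq t$, then
$\sum_i\mu_i=t$, and
\[
(q_t(x),t)=\lambda_v\,(v,0)+\sum_{\lambda_i>0}\lambda_i
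\Big((w_i,0)+\frac{\mu_i}{\lambda_i}(X_i,1)\Big).
\]
For small $\varepsilon$ this is a convex combination of points of the
simplex of $K$ that has $(x,0)$ in its interior. Since $h$ is affine there,
we obtain $(*)$. If $x\notin\Omega$, then $h$ is the identity on that
simplex, so $X'_i=X_i$ whenever $\lambda_i(x)>0$. For small $t$ the point
$(q_t(x),t)$ is outside the support of $h$ too, and $(*)$ follows again.

Let $b_t=h_0^{-1}p_t^{-1}h_tq_t$. If there is no $v$, then $b_t=\id$ for
small $t$. Otherwise, by $(*)$, the support of $b_t$ is within distance
$O(t)$ of $v$. Like every PL map, $(x,t)\mapsto(b_t(x),t)$ is linear on
short segments issuing from $(v,0)$. So on $[0,\delta]$, for small
$\delta$, the isotopy $b$ is a birth conjugated by the translation by $v$.
On the supports this translation agrees with an element of $G_{n-1}$. From
$h_t=p_th_0b_tq_t^{-1}$ and Remark \ref{small} we obtain the first
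assertion.

For the second we repeat the argument with $t$ reversed. Then $b$ is a
death, and we apply Remark \ref{death}.
\end{proof}

\begin{prop}\label{level}
If $h\in G_n$ is level-preserving, then $[h]\in\Sigma\A_{n-1}$.
\end{prop}

\begin{proof}
Let $h$ be affine on the simplices of $K$. For a linear form $\varphi$ on
$\R^{n-1}$ let
\[
S(x,t)=(x,t+\varphi(x)),\qquad h'(x,t)=(h_{t+\varphi(x)}(x),t).
\]
The maps $h'$ and $S^{-1}hS$ differ only in the last coordinate, by
$\varphi(x)-\varphi(h_{t+\varphi(x)}(x))$. So for small $\varphi$ Lemma
\ref{basic} gives $h'\in G_n$ and $[h']=[h]$. The map $h'$ is
level-preserving and affine on the simplices of $S^{-1}K$, whose vertices
have distinct last coordinates for generic $\varphi$. By compactness we can
split an interval outside which $h'_t=\id$ into finitely many intervals of
the two kinds in Lemma \ref{local}. We conclude by the additivity of
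$\chi$.
\end{proof}

\section{The group $\Cone_n$}

A map $F$ is \emph{conical} at $v$ when
$F(v+\lambda y)-F(v)=\lambda(F(v+y)-F(v))$ for all small $y$ and
$0\leq\lambda\leq1$. An \emph{$\varepsilon$-approximation} of $F$ is a PL
map $F'$ that agrees with $F$ outside a compact set and has
$\Lip(F'-F)<\varepsilon$.

\begin{lem}\label{approx}
Let $F$ be a map from $\R^n$ to a Euclidean space that is smooth outside a
finite set $V$, conical at the points of $V$, and affine outside a compact
set. Then for every $\varepsilon>0$ it has an $\varepsilon$-approximation
that agrees with it on $V$.
\end{lem}

\begin{proof}
Choose a cubical grid in which each $v\in V$ is interior to a cube on which
$F$ is conical. Outside these cubes take the standard triangulations of
finer and finer refinements of the grid. Inside them take the cones from
$v$ over the triangulated boundaries. Let $F'$ be affine on the simplices
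and agree with $F$ at the vertices. Outside the cubes, $DF$ is uniformly
continuous and the simplices have finitely many shapes, so $DF'$ tends
uniformly to $DF$. In a cone both derivatives are constant along rays. At a
point $x$ of the base their difference tends to zero on the vectors tangent
to the base, and also on $x-v$, where its value is $F'(x)-F(x)$.
\end{proof}

Let $\Cone_n$ be the group of homeomorphisms of $\R^n$ with compact support
that fix $0$, are conical at $0$, and are diffeomorphisms of
$\R^n-\{0\}$. These maps are bi-Lipschitz. Let $g\in\Cone_n$, or let $g$ be
a diffeomorphism with compact support, and let $\Lambda=\Lip(g^{-1})$. An
$\varepsilon$-approximation $g'$ with $\varepsilon\leq 1/(4\Lambda)$ is in
$G_n$, and $\Lip(g'^{-1})\leq 4\Lambda/3$. By Lemma \ref{basic}(iii) all
such approximations have the same class, which we write $[g]$. This class
is constant along any family of such maps $g$ that is continuous for
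$\Lip$. Approximations of elements of $\Cone_n$ are taken to fix $0$.

\begin{lem}\label{comp}
If $k'$ and $l'$ are sufficiently good approximations of $k,l\in\Cone_n$,
then $k'l'$ and $k'^{-1}$ are arbitrarily good approximations of $kl$ and
$k^{-1}$.
\end{lem}

\begin{proof}
We have $k'l'-kl=(k'-k)l'+(kl'-kl)$, and the first summand has a small
Lipschitz constant. For the second, note that $|l'(x)-l(x)|$ is small
compared with $|l(x)|$, and that $Dk(y)$ is bounded and uniformly
continuous as a function of $(\log|y|,\,y/|y|)$. So
$Dk(l'(x))Dl'(x)-Dk(l(x))Dl(x)$ is uniformly small. For inverses use
$k^{-1}-k'^{-1}=(k^{-1}k'-k^{-1}k)k'^{-1}$ and the same estimate.
\end{proof}

So $g\mapsto[g]$ is a homomorphism from $\Cone_n$ to $\A_n$. Let $\B_n$ be
its image.

\begin{prop}\label{hour}
For $n\geq3$ we have $\Sigma\B_{n-1}\subseteq\B_n$.
\end{prop}

\begin{proof}
Let $k\in\Cone_{n-1}$. Take a function $a(t)$ that equals $|t|$ near 0, is
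smooth elsewhere, is strictly monotone on $[-1,0]$ and on $[0,1]$, and
equals 1 for $|t|\geq1$. Consider the level-preserving homeomorphism $H$
given by
\[
H_t=k\circ(k^{-1})^{a(t)}.
\]
It has compact support and is conical at the origin. Near a point $(0,t)$
with $t\neq0$ it is the identity, since $(k^{-1})^{a}$ agrees with $k^{-1}$
near $0$ for $a>0$. Near a point $(x,0)$ with $x\neq0$ it is $k\times\id$.
Hence $H\in\Cone_n$.

Define $H'$ in the same way from an approximation $k'$ of $k$ and a fine PL
interpolation of $a$. With $y=x/a(t)$, the partial derivatives of
$(k^{-1})^{a(t)}(x)$ in $x$ and $t$ are
\[
Dk^{-1}(y)\quad\text{and}\quad
\dot a(t)\big(k^{-1}(y)-Dk^{-1}(y)\,y\big).
\]
As functions of $(\log|y|,\,y/|y|)$ these are bounded and uniformly
continuous, because $k^{-1}$ is conical at $0$ and is the identity far
away. So they change uniformly little when $k$ and $a$ are replaced by
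their approximations, and the value $(k^{-1})^{a(t)}(x)$ changes by an
amount small compared with $|x|$. The estimate in the proof of Lemma
\ref{comp} then shows that $H'$ is an arbitrarily good approximation of
$H$.

Up to the constant factor $k'$, the isotopy $H'$ is a death of $k'^{-1}$
followed by a birth of $k'^{-1}$. So $[H]=\chi(H')=-\Sigma[k]$.
\end{proof}

\section{Smoothing the last coordinate}

A vector $u$ \emph{raises} a Lipschitz function $f$ at a point when, for
some $c>0$, we have $\partial_uf\geq c$ almost everywhere near this point.
Two PL functions on $\R^n$ are \emph{compatible} when they agree outside a
compact set, and at each point where their values differ some vector raises
both of them.

\begin{lem}\label{compat}
If $f$ and $f'$ are compatible, then $f'=f\circ p$ for some $p\in N_n$.
\end{lem}

\begin{proof}
Triangulate $\R^n$ so that both functions are affine on the simplices. Then
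$f'-f$ is a finite sum $\sum_wc_w\lambda_w$ with $c_w\neq0$. For each $w$
in this sum there is a vector $u_w$ that raises both functions at $w$, and
hence throughout the open star $O_w$ of $w$. Pass from $f$ to $f'$ by
adding the terms $c_w\lambda_w/M$ one at a time, going $M$ times through
the list of the vertices $w$. Every intermediate function is within
$O(1/M)$, for $\Lip$, of a convex combination of $f$ and $f'$. So for large
$M$ each $u_w$ raises all of them throughout $O_w$.

Let $g$ and $g'=g+c_w\lambda_w/M$ be two consecutive functions. On each
maximal open segment of $O_w$ parallel to $u_w$ they increase strictly, and
they agree at its ends. So there is a unique bijection $p$ that fixes the
points outside $O_w$, maps each of these segments to itself, and satisfies
$g'=g\circ p$. It is continuous in $O_w$ by strict monotonicity, and at the
frontier of $O_w$ because $|p(x)-x|=O(\lambda_w(x))$. Its graph is defined
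by linear inequalities and quantifiers, so $p$ is PL. Hence $p$ is a slide.
\end{proof}

We need the following consequence of smoothing theory, valid in all
dimensions (see \cite{Mu60} and \cite{HM74}): a compact smooth manifold
that has a smooth triangulation by a PL ball is diffeomorphic to a disc.

\begin{lem}\label{smooth}
Let $h\in G_n$ be affine on the simplices of a triangulation, and suppose
the last coordinate $f$ of $h$ is not constant on any edge. Then there is a
smooth function $f_1$ without critical points, equal to $t$ outside a
compact set, such that all sufficiently good approximations of $f_1$ are of
the form $f\circ p$ with $p\in N_n$.
\end{lem}

\begin{proof}
Let $V$ be the set of vertices that lie in the support of $h$. At every
point $x\notin V$ some vector raises $f$. If $x$ is outside the support we
take the vertical vector. Otherwise we take a vector along an edge of the
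simplex that has $x$ in its interior. We proceed in three steps.

\smallskip
\emph{Step 1. Smoothing outside $V$.} Let $r$ be a function that is smooth
and positive outside $V$, equals $|x-v|$ near each $v\in V$, and is
constant outside a compact set. Since $f$ is conical at the points of $V$,
by compactness there are $c,\varepsilon_0>0$ with the following property.
For each $x\notin V$ there is a unit vector $u_x$ such that
$\partial_{u_x}f\geq c$ almost everywhere within distance
$\varepsilon_0r(x)$ of $x$. For a smooth even probability density $\psi$
supported in the unit ball let
\[
f_0(x)=\int f(x+\varepsilon r(x)y)\,\psi(y)\,dy.
\]
This function is smooth outside $V$, is conical at the points of $V$,
agrees with $f$ on $V$, and equals $t$ outside a compact set. For small
$\varepsilon$ we have
\[
\partial_{u_x}f_0(x)\geq c-\varepsilon\Lip(r)\Lip(f)\geq c/2.
\]
So every sufficiently good approximation $f'_0$ of $f_0$ that agrees with
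it on $V$ is compatible with $f$. By Lemma \ref{compat}, $f'_0$ is the last
coordinate of an element of $G_n$.

\smallskip
\emph{Step 2. The cone points.} Fix $v\in V$. Let $\varphi_0(y)$ and
$\varphi'(y)$ be the positively homogeneous functions that agree for small
$y$ with $f_0(v+y)-f(v)$ and $f'_0(v+y)-f(v)$. The function $\varphi_0$ has
no critical points outside $0$. Its radial derivative vanishes at its
zeros, so $0$ is a regular value of its restriction to $S^{n-1}$. We claim
that the smooth manifold $D=\{y\in S^{n-1}\mid\varphi_0(y)\leq0\}$ is a
disc.

By the last sentence of Step 1, the cone $\{\varphi'\leq0\}$ is near $0$ PL
homeomorphic to a half-space near a boundary point. So its link is a PL
ball. On a tubular neighbourhood of $\partial D$ in $S^{n-1}$ take
coordinates $(w,\tau)$, with $\tau=\varphi_0$ and $|\tau|<\tau_0$. Take a
bump function $\beta(\tau)$ supported there and equal to 1 for
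$|\tau|\leq\tau_0/2$, and consider
\[
(w,\tau)\mapsto\big(w,\ \tau+\beta(\tau)(\varphi'-\varphi_0)(w,\tau)\big),
\]
extended by the identity. If the approximation is good enough, this is a
homeomorphism of $S^{n-1}$ that maps $\{\varphi'\leq0\}$ onto $D$. It is
smooth and nondegenerate on each spherical simplex of a fan on which
$\varphi'$ is linear. Composed with radial projection, it gives a smooth
triangulation of $D$ by a PL ball. This proves the claim.

By the disc theorem \cite{Pa60}, a smooth isotopy of $S^{n-1}$ carries $D$
to the lower hemisphere. Transport $\varphi_0$ by this isotopy, and then
interpolate linearly between the result and the last coordinate. Extending
homogeneously, we obtain a smooth family $\varphi_s$ of functions without
critical points outside $0$, with $\varphi_1$ the last coordinate.

Take a smooth function $\gamma$ with values in $[0,1]$ that equals 1 near 0
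and vanishes outside a small neighbourhood of 0, and such that
$|\tau\dot\gamma(\tau)|$ is uniformly small. Near each $v\in V$ replace
$f_0$ by
\[
f_s(v+y)=f(v)+\varphi_{s\gamma(|y|)}(y),\qquad 0\leq s\leq1.
\]
Since $\partial_s\varphi_s(y)=O(|y|)$, the derivative of $\gamma$
contributes uniformly little to the gradient. So there is $c'>0$ with
$|\nabla f_s|\geq c'$ outside $V$ for all $s$. The functions $f_s$ satisfy
the hypotheses of Lemma \ref{approx}, agree on $V$, and depend continuously
on $s$ for $\Lip$. The function $f_1$ is affine near $V$. So it is smooth
and has no critical points.

\smallskip
\emph{Step 3. Back to PL functions.} Take $0=s_0<\ldots<s_m=1$ close
together, and good approximations of the $f_{s_i}$ that agree with them on
$V$. Two consecutive approximations are compatible, since at $x\notin V$
the gradient of $f_{s_i}$ raises both. The last of them is compatible with
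every sufficiently good approximation of $f_1$, since the gradient of $f_1$
raises both at every point. It remains to apply Lemma \ref{compat}
repeatedly.
\end{proof}

\begin{prop}\label{split}
$\A_n=\B_n+\Sigma\A_{n-1}$.
\end{prop}

\begin{proof}
Let $h\in G_n$. After conjugating it by a generic rotation we may apply
Lemma \ref{smooth}. Let $f_1=t$ outside a compact subset of $\{|t|<R\}$.
Flowing from the level $t=-R$ along $\nabla f_1/|\nabla f_1|^2$, we obtain
a diffeomorphism of $\R^n$ whose inverse $g_0$ has $f_1$ as its last
coordinate. The map $g_0$ is the identity for $t\leq-R$ and for large
$|x|$. For $t\geq R$ it is $d\times\id$, where $d$ is a diffeomorphism of
$\R^{n-1}$ with compact support.

For $t\geq R$ replace $d$ by $d^{a(t)}$, where $a$ equals 1 near $R$, is
smooth and positive up to some $R'>R$, equals $R'-t$ just before $R'$, and
vanishes after $R'$. The resulting homeomorphism $g$ has compact support
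and the same last coordinate $f_1$. Up to translation of $(0,R')$ to the
origin, it is in $\Cone_n$. So a good approximation $g'$ of $g$ has
$[g']\in\B_n$. By Lemma \ref{smooth} the maps $g'$ and $hp$ have the same
last coordinate for some $p\in N_n$. Then $hpg'^{-1}$ is level-preserving,
and we apply Proposition \ref{level}.
\end{proof}

\section{$\A_n$ and pseudo-isotopies}

Let $\C(S^{n-1})$ be the group of \emph{pseudo-isotopies} of $S^{n-1}$.
These are the diffeomorphisms of $S^{n-1}\times[0,1]$ that are the identity
near the bottom and of the form $d\times\id$ near the top. Extend them to
$S^{n-1}\times\R$, and identify $(y,\tau)$ with $e^{-\tau}y$. Then they
become elements of $\Cone_n$. A smooth family of pseudo-isotopies gives a
family continuous for $\Lip$, so we have a homomorphism
$\pi_0\,\C(S^{n-1})\to\A_n$.

\begin{prop}\label{onto}
The homomorphism $\pi_0\,\C(S^{n-1})\to\A_n$ is onto.
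\end{prop}

\begin{proof}
Since $\A_1=0$, Propositions \ref{split} and \ref{hour} give $\A_n=\B_n$ by
induction on $n$. An element $g$ of $\Cone_n$ is the identity for low
$\tau$, and has the form $(y,\tau)\mapsto(d(y),\tau+e(y))$ for high $\tau$.
Precompose it with $(y,\tau)\mapsto(y,\tau-s\beta(\tau)e(y))$ for
$0\leq s\leq1$, where $\beta$ increases slowly from 0 to 1. This deforms
$g$ in $\Cone_n$ until $e=0$. A further deformation, by conjugation with
reparametrizations of $\tau$, makes it a pseudo-isotopy.
\end{proof}

Write $\Diff_c(\R^n)$ for the group of diffeomorphisms with compact
support, and $\Diff^+$ for the orientation-preserving diffeomorphisms.

\begin{prop}\label{zero}
If $n\neq4,5$, then $\A_n=0$. If $\pi_0\Diff_c(\R^4)=0$, then
$\A_4=\A_5=0$.
\end{prop}

\begin{proof}
Cerf's theorem \cite{C70} says that $\pi_0\,\C(M)=0$ for every closed
simply connected smooth manifold $M$ of dimension at least 5. This settles
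$n\geq6$.

If the top $d$ of a pseudo-isotopy is isotopic to the identity, then the
pseudo-isotopy can be deformed until $d=\id$, and it becomes an element of
$\Diff_c(\R^n)$. So $\A_n=0$ whenever $\Diff^+(S^{n-1})$ and
$\Diff_c(\R^n)$ are connected. The group $\Diff_c(\R^m)$ is connected for
$m=1$, for $m=2$ by \cite{S59}, for $m=3$ by \cite{C68}, and for $m=5$ by
\cite{C70} and the vanishing of the group of homotopy 6-spheres
\cite{KM63}. If it is connected, then so is $\Diff^+(S^m)$. This settles
the remaining cases.
\end{proof}

\Part{III}

\section{$\A_n$ and $\E$}

Let $K$ be a closed combinatorial $n$-manifold. A \emph{chart} is a PL
homeomorphism from $\R^n$ onto an open subset of $|K|$. Given a chart, we
regard the elements of $G_n$ as PL homeomorphisms of $|K|$.

\begin{prop}\label{slide}
If $h\in G_n$ is a slide, then $\Phi(h)=\mj_K$. So in every chart $\Phi$
induces a homomorphism from $\A_n$ to the automorphism group of $K$ in
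$\E$.
\end{prop}

\begin{proof}
After a linear change of the chart, $h$ preserves vertical lines. Take a
box $Q\times[-R,R]$ that has the support of $h$ in its interior.

Let $J$ be a triangulation of $Q$. A \emph{stack} over $J$ is a word
$w_1\ldots w_p$ in the vertices of $J$, with positive numbers
$c_1,\ldots,c_p$, such that the numbers attached to the occurrences of any
one vertex have sum $2R$. Consider the graphs of the functions
$-R+\sum_{i\leq j}c_i\lambda_{w_i}$. The region between two consecutive
graphs is the join of a vertical edge over $w_j$ with a lift of
$\lk(w_j,J)$. These joins make a triangulation of the box.

We show first that $h$ is affine on the simplices of some stack. Take
finitely many hyperplanes such that $h$ is affine on the regions into which
they cut the box. The nonvertical ones are graphs of affine functions.
Truncate these functions to $[-R,R]$, add the constants $\pm R$, and sort
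the values at each point. We obtain PL functions
$-R=\varphi_0\leq\ldots\leq\varphi_m=R$ on $Q$. Choose $J$ so that these
are affine on its simplices, and so that no vertical hyperplane cuts a
simplex. Raising $\varphi_{i-1}$ to $\varphi_i$ one vertex at a time, for
$i=1,\ldots,m$, we obtain the required stack. Its image under $h$ is a
stack with the same word and numbers $c'_j$. We have $c'_j=c_j$ when
$w_j\in\partial Q$.

The two stacks induce the same triangulation on the boundary of the box.
Extend it to the closure of the complement of the box in $|K|$. (Take any
triangulation of that manifold that subdivides the given one on the
boundary, and insert a collar that interpolates between the two.) After a
derived subdivision relative to the boundary, no simplex outside the box
has all its vertices in the box. We obtain two triangulations
$\tau\colon|T|\to|K|$ and $\tau'\colon|T'|\to|K|$, and an isomorphism
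$\theta\colon T\to T'$ with $h\tau=\tau'\theta$.

Consider two operations on stacks. The first transposes two consecutive
distinct letters $w$ and $w'$, not both in $\partial Q$, together with
their numbers. If $\{w,w'\}\notin J$, the triangulation does not change.
Otherwise let $w_-w_+$ and $w'_-w'_+$ be the two vertical edges. They are
sides of a plane trapezoid, and the change is the exchange
\[
\kappa(\{w_+,w'_-\},\{w_-,w'_+\}),
\]
whose complex $L$ is a lift of $\lk(\{w,w'\},J)$. The second operation
merges two consecutive occurrences of a letter not in $\partial Q$, and
adds their numbers. This is a weld. Both operations take place in the
interior of the box. By Remark \ref{geom} they are realized by the identity
map of $|K|$.

With these operations we bring the letters not in $\partial Q$ to the front
of the word and merge the occurrences of each, keeping the order of the
letters in $\partial Q$. Apply the same sequence of operations to both
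stacks. Each merged letter ends with the number $2R$, so both stacks end as
the same stack. Let $\tau_0\colon|T_0|\to|K|$ be its triangulation, and let
$u\colon T\to T_0$ and $u'\colon T'\to T_0$ be the two sequences of
exchanges. The isomorphism $\theta$ carries $u$ to $u'$ and induces the
identity on $T_0$. So $u'\circ\theta=u$ by $(\kappa\ \mathit{nat})$. By
Proposition \ref{Phi} we have
\[
\Phi(\tau_0^{-1}h\tau)=\Phi(\tau_0^{-1}\tau')\circ\theta=u'\circ\theta=u=
\Phi(\tau_0^{-1}\tau),
\]
and hence $\Phi(h)=\mj_K$.
\end{proof}

\section{Coherence of $\E_n$}

We use the following theorem of Hudson and Zeeman (\cite{HZ64}, Theorem 1).
A PL homeomorphism of a closed PL manifold is PL isotopic to the identity
if and only if it is a product of PL homeomorphisms each supported in a
ball. Every ball lies in a chart. So by Corollary \ref{kernel} and
Proposition \ref{slide} we have the following.

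\begin{rem}\label{gen}
For $K$ in $\E_n$, the kernel of $\pi$ on the automorphism group of $K$ is
generated by the images of $\A_n$ in the various charts.
\end{rem}

\begin{thm}\label{defect}
Let $K$ be a closed connected combinatorial $n$-manifold. The functor $\pi$
maps the automorphism group of $K$ in $\E$ onto the PL mapping class group
of $K$. The kernel is abelian, and is a quotient of $\pi_0\,\C(S^{n-1})$.
\end{thm}

\begin{proof}
Surjectivity was shown in Section 7. For $n=1$ the kernel is trivial, since
$\A_1=0$. Let $g$ and $g'$ be supported in charts with images $O$ and $O'$.
If $O\subseteq O'$, then $\Phi(g)$ and $\Phi(g')$ commute because $\A_n$ is
abelian. Otherwise $O$ contains a ball that misses the support of $g'$. We
can conjugate $g$ into this ball within its chart, without changing
$\Phi(g)$, and so $\Phi(g)$ and $\Phi(g')$ commute again. Hence the kernel
is abelian.

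Since $K$ is connected, every ball can be moved into one fixed chart by a
homeomorphism isotopic to the identity. Conjugation by such a homeomorphism
acts trivially on the kernel. So the kernel is the image of $\A_n$ in that
one chart, and we apply Proposition \ref{onto}.
\end{proof}

\begin{thm}[Coherence]\label{main}
Let $n\neq4,5$, and let $u$ and $v$ be arrow terms of $\E_n$ with the same
source and the same target. Then $u=v$ in $\E_n$ if and only if their
realizations are PL isotopic. If $\pi_0\Diff_c(\R^4)=0$, the same holds for
$n=4$ and $n=5$.
\end{thm}

\begin{proof}
From left to right this is Lemma \ref{sound} with Remark \ref{isot}.
Conversely, if $\pi(u)=\pi(v)$, then $v^{-1}\circ u$ is in the kernel of
$\pi$, which is trivial by Remark \ref{gen} and Proposition \ref{zero}.
\end{proof}

In other words, for $n\neq4,5$ the category $\E_n$ is isomorphic to the
groupoid of closed combinatorial $n$-manifolds and isotopy classes of PL
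homeomorphisms. Suppose we assign objects of some category to these
manifolds, and arrows to the isomorphisms and exchanges. The assignment
comes from a functor on that groupoid exactly when it satisfies the
equations of Section 3.

By $(\kappa\ \mathit{tri})$ every exchange can be eliminated in favour of a
subdivision and a weld. So the theorem gives also a complete set of
relations among Alexander's moves alone. Finally, an orientation-preserving
PL homeomorphism of a sphere is PL isotopic to the identity (see
\cite{RS72}, Chapter 3), and so for spheres coherence takes its classical
form.

\begin{cor}
Let $n\neq4,5$. Every diagram of exchanges and orientation-preserving
isomorphisms between oriented combinatorial $n$-spheres, in which the
exchanges carry the orientations along, commutes in $\E$.
\end{cor}

\section{Incoherence of $\E$}

Everything in Part I holds for arbitrary complexes. We show now that
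Theorem \ref{main} does not. We use the following result (\cite{H78},
Theorem 4.1; see also \cite{HS76}). For $k\geq6$, the $k$-dimensional torus
has infinitely many PL homeomorphisms that are PL pseudo-isotopic to the
identity and pairwise not isotopic, even topologically.

\begin{thm}\label{fail}
Let $K$ triangulate the suspension of a torus $N$ of dimension at least 6.
Then the automorphism group of $K$ in $\E$ has infinitely many elements
whose realizations are PL isotopic to the identity.
\end{thm}

\begin{proof}
Every complex in the component of $K$ has exactly two singular points, and
they are vertices. Consider the space of germs of straight segments issuing
from these points, topologized as the union of their links. A PL
homeomorphism induces a homeomorphism of these spaces.

Let $p$ be a singular vertex and $\kappa(A,B)$ an exchange. We cannot have
$A=\{p\}$, since $h_z(p)$ would then be interior to a simplex of positive
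dimension. So $h_z(p)=p$, and $h_z$ maps the direction $y$ at $p$ to the
direction
\[
y-\Big(\min_{a\in A-\{p\}}\frac{y_a}{z_a}\Big)\,z.
\]
This depends continuously on $(y,z)$, and $z$ ranges over a convex set.
With Lemma \ref{sound} it follows that the topological isotopy class of the
map induced on directions depends only on the arrow of $\E$, and not on the
arrow term or its realization. By Proposition \ref{Phi}, for the arrow
$\Phi(h)$ it is the class of the map induced by $h$.

Write $|K|$ as $N\times[0,1]$ with a cone attached at each end. Let $c$ be
a PL pseudo-isotopy from the identity to a homeomorphism $d$ of $N$. Let
$h_c$ be the identity on the lower cone, $c$ on $N\times[0,1]$, and the
cone on $d$ on the upper cone. The union of $N\times[0,1]$ and the upper
cone is again a cone, and $h_c$ fixes its base. So by Alexander's trick
$h_c$ is PL isotopic to the identity. On the directions at the upper
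singular point it induces $d$. Hence pairwise nonisotopic homeomorphisms
$d$ give distinct arrows $\Phi(h_c)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A30} J.W. Alexander, \emph{The combinatorial theory of complexes},
Ann. of Math. 31 (1930), 292--320.

\bibitem{BLM24} J. Beck, A. Losev and P. Mnev, \emph{Combinatorial 2d higher
topological quantum field theory from a local cyclic $A_\infty$ algebra},
arXiv:2402.04468.

\bibitem{C68} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de
dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem{C70} J. Cerf, \emph{La stratification naturelle des espaces de
fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la
pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem{CL24} P.-L. Curien and G. Laplante-Anfossi, \emph{Topological
proofs of categorical coherence}, Cah. Topol. G\'eom. Diff\'er. Cat\'eg. 65
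(2024).

\bibitem{DRS10} J.A. De Loera, J. Rambau and F. Santos,
\emph{Triangulations: Structures for Algorithms and Applications},
Springer, 2010.

\bibitem{DP15} K. Do\v sen and Z. Petri\'c, \emph{Weak Cat-operads}, Log.
Methods Comput. Sci. 11(1:10) (2015), 1--23.

\bibitem{E70} D.B.A. Epstein, \emph{The simplicity of certain groups of
homeomorphisms}, Compositio Math. 22 (1970), 165--173.

\bibitem{FMN19} D.A. Fedoseev, V.O. Manturov and I.M. Nikonov,
\emph{Manifolds of triangulations, braid groups of manifolds, and the
groups $\Gamma_n^k$}, arXiv:1912.02695.

\bibitem{G04} A.A. Gaifullin, \emph{Local formulae for combinatorial
Pontryagin classes}, Izv. Math. 68 (2004), 861--910.

\bibitem{GKZ94} I.M. Gelfand, M.M. Kapranov and A.V. Zelevinsky,
\emph{Discriminants, Resultants, and Multidimensional Determinants},
Birkh\"auser, 1994.

\bibitem{H78} A.E. Hatcher, \emph{Concordance spaces, higher
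simple-homotopy theory, and applications}, Proc. Sympos. Pure Math. 32,
Part 1 (1978), 3--21.

\bibitem{HM74} M.W. Hirsch and B. Mazur, \emph{Smoothings of Piecewise
Linear Manifolds}, Ann. of Math. Studies 80, Princeton, 1974.

\bibitem{HS76} W.-C. Hsiang and R.W. Sharpe, \emph{Parametrized surgery and
isotopy}, Pacific J. Math. 67 (1976), 401--459.

\bibitem{HZ64} J.F.P. Hudson and E.C. Zeeman, \emph{On combinatorial
isotopy}, Publ. Math. IH\'ES 19 (1964), 69--94.

\bibitem{KM63} M.A. Kervaire and J.W. Milnor, \emph{Groups of homotopy
spheres I}, Ann. of Math. 77 (1963), 504--537.

\bibitem{K22} I.G. Korepanov, \emph{Odd-gon relations and their
cohomology}, arXiv:2205.00405.

\bibitem{L99} W.B.R. Lickorish, \emph{Simplicial moves on complexes and
manifolds}, Geom. Topol. Monogr. 2 (1999), 299--320.

\bibitem{ML63} S. Mac Lane, \emph{Natural associativity and commutativity},
Rice Univ. Studies 49 (1963), 28--46.

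\bibitem{Mn07} N. Mn\"ev, \emph{Combinatorial fiber bundles and
fragmentation of a fiberwise PL-homeomorphism}, arXiv:0708.4039.

\bibitem{Mo96} R. Morelli, \emph{The birational geometry of toric
varieties}, J. Algebraic Geom. 5 (1996), 751--782.

\bibitem{Mu60} J.R. Munkres, \emph{Obstructions to the smoothing of
piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960),
521--554.

\bibitem{Mu66} J.R. Munkres, \emph{Elementary Differential Topology}, Ann.
of Math. Studies 54, Princeton, 1966.

\bibitem{N26} M.H.A. Newman, \emph{On the foundations of combinatory
analysis situs}, Proc. Royal Acad. Amsterdam 29 (1926), 610--641.

\bibitem{P91} U. Pachner, \emph{P.L. homeomorphic manifolds are equivalent
by elementary shellings}, European J. Combin. 12 (1991), 129--145.

\bibitem{Pa60} R.S. Palais, \emph{Extending diffeomorphisms}, Proc. Amer.
Math. Soc. 11 (1960), 274--277.

\bibitem{Pe12} R.C. Penner, \emph{Decorated Teichm\"uller Theory}, European
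Mathematical Society, 2012.

\bibitem{RS72} C.P. Rourke and B.J. Sanderson, \emph{Introduction to
Piecewise-Linear Topology}, Springer, 1972.

\bibitem{S59} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer.
Math. Soc. 10 (1959), 621--626.

\bibitem{W97} J. W\l odarczyk, \emph{Decomposition of birational toric maps
in blow-ups and blow-downs}, Trans. Amer. Math. Soc. 349 (1997), 373--411.

\end{thebibliography}

\end{document}
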